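\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=2.9cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\sech}{\operatorname{sech}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Localization of water waves]{Anderson localization of linear water waves over a random bottom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two-dimensional linear water waves over a random bottom are localized at all frequencies and for any strength of the disorder: almost surely, the Dirichlet-to-Neumann operator has pure point spectrum with exponentially decaying eigenfunctions. A conformal map and a Rellich--Pohozaev identity show that the solutions of moderate growth of the underlying Steklov problem always form a plane. We then prove that translations act on this plane with a positive Lyapunov exponent.
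\end{abstract}
\subjclass{76B15 (35P05, 47B80, 37H15)}
\keywords{Water waves, Anderson localization, Steklov problem, Lyapunov exponent}
\maketitle

\section{Introduction}
This paper concerns small time-harmonic waves on a layer of water $\Omega=\{-h(x)<y<0\}$ whose depth $h$ is random. The velocity potential solves the Steklov problem
\begin{equation}\label{eq:main}
\Delta\Phi=0\ \text{in }\Omega,\qquad \partial_n\Phi=0\ \text{on }\{y=-h(x)\},\qquad \partial_y\Phi=\nu\Phi\ \text{on }\{y=0\},
\end{equation}
where $\nu\ge0$ is the squared frequency divided by the gravitational acceleration $g$. Equivalently, $\ph=\Phi(\cdot,0)$ solves $G\ph=\nu\ph$. Here the Dirichlet-to-Neumann operator $G$ is the self-adjoint operator in $L^2(\R)$ with quadratic form
\begin{equation}\label{eq:form}
\min\Big\{\int_\Omega|\nabla\Phi|^2\;:\;\Phi(\cdot,0)=\ph\Big\},\qquad \ph\in H^{1/2}(\R).
\end{equation}
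A surface released from rest with elevation $\eta_0$ evolves as $\eta(t)=\cos(t\sqrt{gG})\eta_0$. We refer to \cite{KMV,Lannes} for the model.

We consider depths of the form
\begin{equation}\label{eq:depth}
h_\omega(x)=h_0(x)+\sum_{j\in\Z}\omega_j\,b(x-j),
\end{equation}
where $h_0\in C^2(\R)$ is $1$-periodic, for instance constant, and $b\in C^2_c(\R)$ is nonnegative and not identically zero. The $\omega_j$ are independent with a common law $\mu$, whose support $I$ is compact and has at least two points. We require
\begin{equation}\label{eq:bounds}
0<h_-\le h_\omega\le h_+\qquad\text{for all }\omega\in I^\Z.
\end{equation}
The corresponding domain and operator are denoted by $\Omega_\omega$ and $G_\omega$.

Guazzelli, Guyon and Souillard \cite{GGS} predicted in 1983 that a random bottom localizes water waves, on the basis of the shallow water equation. Devillard, Dunlop and Souillard \cite{DDS} extended the prediction to the full problem \eqref{eq:main} by an approximate transfer matrix method, and the effect has been observed in wave tanks \cite{BGP,RNF}. To our knowledge, localization has not been proved for \eqref{eq:main} in any range of frequencies. Our main result establishes it for the whole spectrum.

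\begin{theorem}\label{thm:loc}
Assume \eqref{eq:depth}--\eqref{eq:bounds}, and that $\mu$ is not purely singular. Then, almost surely, $L^2(\R)$ has an orthonormal basis of eigenfunctions of $G_\omega$, all eigenvalues are simple, and every eigenfunction decays exponentially. In particular, for every $\eta_0\in L^2(\R)$,
\begin{equation}\label{eq:tight}
\lim_{r\to\infty}\ \sup_{t\in\R}\int_{|x|>r}|\eta(t,x)|^2\,dx=0 .
\end{equation}
\end{theorem}

The difficulty is that $G_\omega$ is nonlocal. Seen as an evolution in $x$, problem \eqref{eq:main} is ill-posed and has infinitely many evanescent modes, all coupled by the bottom. We overcome this with the strategy of DelaTorre, Mancini, Pistoia and Provenzano \cite{DMPP}. They pass by conformal maps between a weighted {\em nonlocal} eigenvalue problem on the line and a {\em Steklov} problem, and use a Rellich--Pohozaev identity to determine the dimension of an eigenspace. In our case, a conformal map onto a strip turns \eqref{eq:main} into
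\begin{equation}\label{eq:strip}
D\tanh D\;u=\nu\rho_\omega u\quad\text{in }\R,\qquad D=-i\partial_\xi ,
\end{equation}
with a weight satisfying $|\rho_\omega'|<\pi\rho_\omega$. This inequality gives a sign to the Rellich--Pohozaev identity for the vector fields $e^{\pm\pi\zeta}$. As a consequence, the rate $e^{\pm\pi\xi/2}$ separates two solutions from all the others, for every bottom and every frequency.

Let $E_\omega(\nu)$ be the space of solutions in $L^2(e^{-\pi|\xi|}d\xi)$, and let $\gamma(\nu)$ be the top Lyapunov exponent of the translation $x\mapsto x+1$ acting on these spaces. Precise definitions are given in Section \ref{sub:plane}. The next result holds also for singular laws.

\begin{theorem}\label{thm:lyap}
Assume \eqref{eq:depth}--\eqref{eq:bounds}.
\begin{enumerate}
\item For all $\omega\in I^\Z$ and $\nu\ge0$, the space $E_\omega(\nu)$ has dimension two.
\item We have $0<\gamma(\nu)\le\pi/(2h_-)$ for all $\nu$ outside a locally finite subset of $[0,\infty)$.
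\item Almost surely, $G_\omega$ has no absolutely continuous spectrum.
\end{enumerate}
\end{theorem}

In Theorem \ref{thm:loc}, an eigenfunction with eigenvalue $\nu$ is $O(e^{-(\gamma(\nu)-\eps)|x|})$ for every $\eps>0$. We do not prove that the spectrum is pure point when $\mu$ is singular.

\medskip
Let us compare these results with earlier ones. Water waves over random bottoms have been analyzed in asymptotic regimes, by Nachbin and Papanicolaou \cite{NP}, Nachbin \cite{Nachbin}, and de Bouard, Craig, D\'iaz-Espinosa, Guyenne and Sulem \cite{BCDGS}. Conformal coordinates for a rough bottom go back to Hamilton \cite{Hamilton}, and identities of Rellich type are classical in the uniqueness theory of \eqref{eq:main}, see \cite{KMV}. The behavior \eqref{eq:tight} is opposite to the local energy decay proved by Maity, Ocqueteau and Tucsnak \cite{MOT} in the presence of one obstacle.

For Schr\"odinger operators, localization at all energies is known on the line \cite{GMP,DSS} and on discrete strips \cite{KLS}, where finite transfer matrices exist from the start. For a waveguide with random boundary, Kleespies and Stollmann \cite{KS} proved localization near the bottom of the spectrum.

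Once the problem is reduced to the plane $E_\omega(\nu)$, we rely on known ideas. The resulting matrices are not independent, since each depends on the whole bottom. We therefore use Ledrappier's theorem \cite{Led} together with holonomies, as in Bonatti, G\'omez-Mont and Viana \cite{BGV} and Avila, Damanik and Zhang \cite{ADZ}. The use of a commutator which is analytic in the spectral parameter follows \cite{BDF}. The passage from Lyapunov exponents to point spectrum by spectral averaging is due to Kotani \cite{Kotani} and Simon and Wolff \cite{SW}.

\medskip
Section \ref{sec:prel} contains the Rellich--Pohozaev identity and the results that we quote. In Section \ref{sec:proof} we reduce \eqref{eq:main} to a two-dimensional problem and deduce both theorems from the positivity of $\gamma$. This positivity is proved in Section \ref{sec:pos}.

\section{Preliminaries and known results}\label{sec:prel}
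Functions are real-valued. We set
$$
X_\pm=L^2(\R,e^{\pm\pi\xi}d\xi),\qquad Y=X_++X_-=L^2(\R,e^{-\pi|\xi|}d\xi),\qquad Z=X_+\cap X_- .
$$
The pairing $\langle f,u\rangle=\int_\R fu$ identifies $X_-$ with the dual of $X_+$, and $Y$ with the dual of $Z$. The space $\mathcal P$ of affine functions lies in $Y$, and $\mathcal P\cap X_\pm=\{0\}$.

Let $\Sigma=\{\zeta=\xi+i\psi:-1<\psi<0\}$. The functions
$$
k_\pm(\zeta)=-\frac1\pi\ln|1-e^{\mp\pi\zeta}|
$$
are Neumann Green functions of $\Sigma$ with pole at $0$. Let $K_\pm$ be the convolution with $k_\pm$ on $\R$. Since $e^{\pm\pi\xi/2}k_\pm\in L^1\cap L^2$, the operator $K_\pm$ is bounded on $X_\pm$, and also from $X_\pm$ to $L^\infty_{loc}$. We have $k_+(-\xi)=k_-(\xi)$, $k_+(\xi)-k_-(\xi)=\xi$ and $k_\pm'=\pm\frac12-\frac12\coth\frac{\pi\xi}2$. Hence $K_+^*=K_-$, and
\begin{equation}\label{eq:K}
(K_+-K_-)\sigma(\xi)=\int_\R(\xi-s)\sigma(s)\,ds,\qquad K_\pm\chi''=-D\coth D\,\chi,
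\end{equation}
for $\sigma\in Z$ and $\chi\in C_c^\infty(\R)$. Define a bounded operator on $Y$ by
$$
K\sigma=K_+(\sigma\one_{\xi<0})+K_-(\sigma\one_{\xi>0}).
$$
By \eqref{eq:K}, $K\sigma-K_\pm\sigma\in\mathcal P$ for $\sigma\in X_\pm$, and $K$ commutes with translations modulo $\mathcal P$.

The following is the Rellich--Pohozaev identity for the holomorphic field $e^{\pi\zeta}$, which is tangent to both sides of $\Sigma$.

\begin{lemma}\label{lem:RP}
If $\sigma\in X_+$ and $u=K_+\sigma$, then
$$
\|u'\|_{X_+}\le\|\sigma\|_{X_+}\qquad\text{and}\qquad\int_\R e^{\pi\xi}u'\sigma\,d\xi=0 .
$$
\end{lemma}
\begin{proof}
We have $e^{\pi\xi/2}k_+'=-\mathrm{p.v.}\,(2\sinh\frac{\pi\xi}2)^{-1}$. Taking the Fourier transform,
$$
e^{\pi\xi/2}u'=i\tanh D\,(e^{\pi\xi/2}\sigma).
$$
The operator $i\tanh D$ is a skew-adjoint contraction of $L^2(\R)$.
\end{proof}

We shall quote three facts on matrices and two on self-adjoint operators.

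\begin{proposition}\label{prop:matrices}
\begin{enumerate}
\item {\rm(\cite{Led}, \cite[Theorem 7.2]{Viana})} Let $f$ be a measure-preserving, possibly non-invertible, map of a standard probability space. Let $x\mapsto A(x)\in GL_2(\R)$ be measurable and bounded with bounded inverse, with two equal Lyapunov exponents. Let $m$ be an invariant probability of $(x,v)\mapsto(f(x),A(x)v)$, $v\in\R\mathbb P^1$, which projects to the given measure. Then its conditional measures satisfy $A(x)_*m_x=m_{f(x)}$ almost everywhere.
\item {\rm(\cite{Ruelle})} Let $A_n\in SL_2(\R)$ be bounded, with $\frac1n\ln\|A_n\cdots A_1\|\to\gamma>0$. Then there is a line such that $\frac1n\ln|A_n\cdots A_1v|$ tends to $-\gamma$ for $v\neq0$ on this line, and to $\gamma$ for $v$ off it.
\item {\rm(\cite{Furst})} A probability on $\R\mathbb P^1$ either is supported on at most two points, or has a compact stabilizer in $PGL_2(\R)$.
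\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:operators}
\begin{enumerate}
\item {\rm(\cite{PSW})} Let $L\ge0$ be self-adjoint in $L^2(\R,dm)$, and let $w\ge1$ be a function such that $w^{-1}(L+1)^{-1}$ is Hilbert--Schmidt. For almost every $\nu$ with respect to the spectral measure of $L$, there is $u\ne0$ with $u/w\in L^2$ such that $\int u\,(L-\nu)\chi\,dm=0$ for all $\chi$ in the domain of $L$ with $w\chi,\,wL\chi\in L^2$.
\item {\rm(\cite{BS,GMN})} Let $L_t=L+V_t$ be self-adjoint for $t$ in a compact interval, where $V_t$ is $C^1$ in trace norm and $V_t'\ge0$. Then the measure
$$
\mathcal N\mapsto\int\operatorname{tr}\big(V_t'\one_{\mathcal N}(L_t)\big)\,dt
$$
is absolutely continuous. Its density is the spectral shift function.
\end{enumerate}
\end{proposition}

\section{Proof of Theorem \ref{thm:loc}}\label{sec:proof}
We first move the bottom into a weight, and then isolate two solutions of the weighted problem. Let $\hat I$ be the convex hull of $I$. The bounds \eqref{eq:bounds} persist on the compact space $\hat I^\Z$, where all the objects below are defined. We write $(\theta\omega)_j=\omega_{j+1}$, so that $h_{\theta\omega}=h_\omega(\cdot+1)$.

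\subsection{An equivalent problem on a strip}
Let $\zeta_\omega=\xi_\omega+i\psi_\omega$ be the conformal map of $\Omega_\omega$ onto $\Sigma$ which preserves both ends and fixes $0$. Then $\psi_\omega$ is the bounded harmonic function equal to $0$ on the surface and to $-1$ on the bottom. The depths are bounded in $C^2$. By Schauder estimates and Hopf's lemma, $\zeta_\omega'$ is uniformly H\"older continuous, and $|\zeta_\omega'|$ is bounded above and below uniformly. By compactness and uniqueness, $\zeta_\omega$ and $\zeta_\omega'$ depend continuously on $\omega$, locally uniformly up to the boundary.

Let $x_\omega:\R\to\R$ be the inverse of the restriction of $\xi_\omega$ to the surface, and put
$$
\rho_\omega=x_\omega',\qquad\tau(\omega)=\xi_\omega(1).
$$
Then $\rho_{\theta\omega}=\rho_\omega(\cdot+\tau(\omega))$. The form \eqref{eq:form} is conformally invariant, and the Dirichlet-to-Neumann operator of $\Sigma$ is $D\tanh D$. Therefore the unitary map $\ph\mapsto u=\ph\circ x_\omega$ takes $G_\omega$ to
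$$
L_\omega=\rho_\omega^{-1}D\tanh D\quad\text{in }L^2(\R,\rho_\omega d\xi),
$$
with domain $H^1(\R)$. This gives \eqref{eq:strip}.

\begin{lemma}\label{lem:rho}
The weight $\rho=\rho_\omega\in C^1(\R)$ satisfies
\begin{equation}\label{eq:rho}
\rho\le h_+,\qquad\pi\rho-|\rho'|\ge\pi h_- .
\end{equation}
Assume that $\omega_j=\omega'_j$ for all $j\ge n_0$. Then the limit
$$
c^+=c^+(\omega,\omega')=\lim_{x\to+\infty}\big(\xi_{\omega'}(x)-\xi_\omega(x)\big)
$$
exists and is continuous on the set of such pairs, and
\begin{equation}\label{eq:tail}
|\rho_{\omega'}(\xi+c^+)-\rho_\omega(\xi)|+|x_{\omega'}(\xi+c^+)-x_\omega(\xi)|\le C(n_0)e^{-\pi\xi}\quad\text{for }\xi\ge0 .
\end{equation}
The symmetric statement, with a limit $c^-$ at $-\infty$, holds if $\omega_j=\omega_j'$ for all $j\le n_0$.
\end{lemma}
\begin{proof}
The function $y\circ\zeta_\omega^{-1}$ is bounded and harmonic in $\Sigma$. It vanishes on the top, where its normal derivative is $\rho$. On the bottom it equals $-\tilde h$, with $h_-\le\tilde h\le h_+$. Hence
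$$
\rho=\frac D{\sinh D}\,\tilde h=\kappa*\tilde h,\qquad\kappa(\xi)=\frac\pi4\sech^2\frac{\pi\xi}2 .
$$
The kernel $\kappa$ has integral $1$. The kernels $\pi\kappa\pm\kappa'=\pi\kappa\,(1\mp\tanh\frac{\pi\xi}2)$ are positive and have integral $\pi$. This proves \eqref{eq:rho}.

Now let $\omega,\omega'$ be as in the statement. As $\zeta_\omega'$ is uniformly bounded, there is $\xi_0=\xi_0(n_0)$ such that $\zeta_\omega^{-1}$ maps $\Sigma\cap\{\xi>\xi_0\}$ into the region where the two depths agree. In this half-strip, $(\psi_{\omega'}-\psi_\omega)\circ\zeta_\omega^{-1}$ is harmonic, bounded by $1$, and zero on both sides. Its sine series shows that its gradient is $O(e^{-\pi\xi})$ for $\xi>\xi_0+1$. By the Cauchy--Riemann equations, the function $f=\xi_{\omega'}\circ x_\omega$ satisfies
$$
f'(\xi)=1+O(e^{-\pi\xi}),\qquad f(\xi)=\xi+c^++O(e^{-\pi\xi}).
$$
The errors are uniform, so $c^+$ is continuous. Finally, \eqref{eq:tail} follows from \eqref{eq:rho} and the identities $x_{\omega'}\circ f=x_\omega$ and $(\rho_{\omega'}\circ f)f'=\rho_\omega$.
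\end{proof}

\subsection{An equivalent problem in dimension two}\label{sub:plane}
Let $\rho$ be any weight satisfying \eqref{eq:rho}.

\begin{lemma}\label{lem:inv}
For every $\nu\ge0$, the operators $\mathrm{Id}-\nu\rho K_\pm$ are invertible on $X_\pm$. The operators
$$
R_\pm(\rho)=K_\pm(\mathrm{Id}-\nu\rho K_\pm)^{-1}
$$
are real-analytic in $\nu$, and bounded uniformly in $\rho$ and locally uniformly in $\nu$. They are strongly continuous under pointwise convergence of $\rho$, and $R_+^*=R_-$.
\end{lemma}
\begin{proof}
By reflection, it is enough to consider the sign $+$. All norms are taken in $X_+$. Let $\sigma\in X_+$, $u=K_+\sigma$ and $f=\sigma-\nu\rho u$. Lemma \ref{lem:RP} and an integration by parts give
$$
\frac\nu2\int_\R(\pi\rho+\rho')e^{\pi\xi}u^2=\int_\R e^{\pi\xi}fu'\le\|f\|\,\|\sigma\| .
$$
By \eqref{eq:rho}, the left-hand side is at least $\frac12\nu\pi h_-\|u\|^2$. Since $\|\sigma\|\le\nu h_+\|u\|+\|f\|$, Young's inequality yields
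$$
\|\sigma\|\le\Big(2+\frac{2\nu h_+^2}{\pi h_-}\Big)\|f\| .
$$
Invertibility follows by the method of continuity, starting from $\nu=0$. Analyticity and the bounds follow as well. Strong continuity is a consequence of dominated convergence and
$$
R_+(\tilde\rho)-R_+(\rho)=\nu R_+(\tilde\rho)(\tilde\rho-\rho)R_+(\rho).
$$
The last claim follows from $K_+^*=K_-$.
\end{proof}

Note that $\mathrm{Id}-\nu K_\pm\rho$ is invertible on $X_\pm$ too, and that $w=R_\pm f$ solves $w=K_\pm(\nu\rho w+f)$. We write \eqref{eq:strip} in integral form and define
$$
E(\rho)=\{u\in Y\;:\;u-\nu K(\rho u)\in\mathcal P\}.
$$
This definition is compatible with translations. If $u\in E(\rho)\cap X_\pm$, then $u-\nu K_\pm(\rho u)$ belongs to $\mathcal P\cap X_\pm$ and so vanishes. Hence
\begin{equation}\label{eq:nofast}
E(\rho)\cap X_\pm=\{0\}.
\end{equation}

\begin{proposition}\label{prop:plane}
Let $\nu\ge0$.
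\begin{enumerate}
\item The space $E(\rho)$ has dimension two.
\item The operator $J=R_+-R_-$ maps $Z$ onto $E(\rho)$, and $\varpi(Jf,u)=\langle f,u\rangle$ defines a non-degenerate antisymmetric form on $E(\rho)$.
\item If $u/(1+|\xi|)\in L^2(\R)$ and $D\tanh D\,u=\nu\rho u$ in $\mathcal S'(\R)$, then $u\in E(\rho)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) The map $\mathrm{Id}-\nu K\rho:Y\to Y/\mathcal P$ is onto. Indeed, given $f=f_++f_-$ with $f_\pm\in X_\pm$, we solve $u_\pm-\nu K_\pm(\rho u_\pm)=f_\pm$ and take $u=u_++u_-$. By the stability of the index, the dimension of the kernel does not depend on $\nu\ge0$. For $\nu=0$ the kernel is $\mathcal P$.

(2) For $f\in Z$, we subtract the equations of $R_\pm f$ and use \eqref{eq:K} to get $Jf\in E(\rho)$. Suppose that $Jf=0$. Then $w=R_\pm f$ and $\sigma=\nu\rho w+f$ lie in $Z$, and $K_+\sigma=K_-\sigma=w$. By \eqref{eq:K}, $\sigma$ is orthogonal to $\mathcal P$. So, for every $u\in E(\rho)$,
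$$
\langle\sigma,u\rangle=\nu\langle\sigma,K(\rho u)\rangle=\nu\langle w,\rho u\rangle,
$$
that is, $\langle f,u\rangle=0$. Thus $\ker J$ is contained in the annihilator of $E(\rho)$, which has codimension two. It follows that $J$ is onto and that $\ker J$ equals this annihilator. Hence $\varpi$ is well defined and non-degenerate. It is antisymmetric because $R_+^*=R_-$.

(3) For $\chi\in C_c^\infty(\R)$, the function $D\coth D\,\chi$ belongs to $\mathcal S(\R)$. By \eqref{eq:K} and the equation,
$$
\langle\chi'',\nu K(\rho u)\rangle=-\langle D\coth D\,\chi,\nu\rho u\rangle=\langle\chi'',u\rangle .
$$
So $u-\nu K(\rho u)$ is affine.
\end{proof}

We set $E_\omega=E_\omega(\nu)=E(\rho_\omega)$, with the norm of $Y$. This proves Theorem \ref{thm:lyap}(1). Suitable pairs $Jf_1,Jf_2$ give local bases of $E_\omega$, which are continuous in $(\omega,\nu)$ and analytic in $\nu$. So these planes form a continuous bundle, on which $\varpi$ is continuous. The maps
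$$
A_\omega:E_\omega\to E_{\theta\omega},\qquad A_\omega u=u(\cdot+\tau(\omega)),
$$
preserve $\varpi$. In suitable Borel bases, whose Euclidean norms are uniformly equivalent to the norm of $Y$, they are bounded matrices in $SL_2(\R)$. Let $A^n_\omega u=u(\cdot+\xi_\omega(n))$, $n\in\Z$, be their iterates. By the Furstenberg--Kesten theorem, for each $\nu$ there is a number $\gamma(\nu)\ge0$ such that, almost surely,
\begin{equation}\label{eq:FK}
\lim_{n\to\pm\infty}\frac1{|n|}\ln\|A_\omega^n\|=\gamma(\nu).
\end{equation}
Since $\|A_\omega\|\le e^{\pi\tau(\omega)/2}$ and $\tau\le1/h_-$, we have $\gamma\le\pi/(2h_-)$.

Next we compare two bottoms which agree near one end.

\begin{lemma}\label{lem:hol}
Assume that $\omega_j=\omega'_j$ for $j\ge n_0$. For each $u\in E_\omega$ there is a unique $H^+_{\omega,\omega'}u\in E_{\omega'}$ such that
$$
(H^+_{\omega,\omega'}u)(\cdot+c^+)-u\in X_+ .
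$$
For fixed $n_0$, the map $H^+_{\omega,\omega'}$ is continuous in $(\omega,\omega')$. It is analytic in $\nu$, and
\begin{equation}\label{eq:hol}
H^+_{\omega',\omega''}H^+_{\omega,\omega'}=H^+_{\omega,\omega''},\qquad H^+_{\omega,\omega}=\mathrm{Id},\qquad A_{\omega'}H^+_{\omega,\omega'}=H^+_{\theta\omega,\theta\omega'}A_\omega .
\end{equation}
Maps $H^-_{\omega,\omega'}$ with the same properties are defined by $c^-$ and $X_-$, when $\omega_j=\omega_j'$ for $j\le n_0$.
\end{lemma}
\begin{proof}
Let $\rho=\rho_\omega$ and $\tilde\rho=\rho_{\omega'}(\cdot+c^+)$. By \eqref{eq:tail}, $|\tilde\rho-\rho|\le C\min\{1,e^{-\pi\xi}\}$. So the multiplication by $\tilde\rho-\rho$ maps $Y$ into $X_+$. The function
\begin{equation}\label{eq:holformula}
\tilde u=u+\nu R_+(\tilde\rho)\big[(\tilde\rho-\rho)u\big]
\end{equation}
belongs to $E(\tilde\rho)$, and we set $H^+_{\omega,\omega'}u=\tilde u(\cdot-c^+)$. Uniqueness follows from \eqref{eq:nofast}. It implies \eqref{eq:hol}, because $c^+$ is additive and
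$$
c^+(\theta\omega,\theta\omega')=c^+(\omega,\omega')+\tau(\omega)-\tau(\omega').
$$
Continuity and analyticity follow from \eqref{eq:holformula}, Lemma \ref{lem:inv} and dominated convergence.
\end{proof}

\subsection{Proof of Theorem \ref{thm:loc}: conclusion}
We need one more lemma, on the effect of a single variable $\omega_0$.

\begin{lemma}\label{lem:avg}
Fix $(\omega_j)_{j\ne0}$, and let $G_t$ be the operator obtained for $\omega_0=t\in\hat I$. If $\mathcal N\subset\R$ is a Borel set of Lebesgue measure zero, then $\one_{\mathcal N}(G_t)=0$ for almost every $t$.
\end{lemma}
\begin{proof}
Let $\Phi_t$ be the minimizer in \eqref{eq:form}. Near the moving part of the bottom it is bounded in $C^{1,\alpha}$, uniformly in $t$. We extend it across the bottom and use it as a competitor for nearby values of $t$. This gives Hadamard's formula
$$
\frac d{dt}\langle G_t\ph,\ph\rangle=\int_\R b(x)\,|\nabla\Phi_t(x,-h_t(x))|^2dx .
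$$
In the strip, the bottom values of $\Phi_t$ are $s*(\ph\circ x_t)$, where $s(\xi)=\frac12\sech\frac{\pi\xi}2$ is the kernel of $\sech D$. The gradient is tangential on the bottom. So the right-hand side equals $\|B_t\ph\|_{L^2}^2$, where
$$
B_t\ph(\xi)=\beta_t(\xi)\int_\R s'(\xi-\xi_t(x))\,\xi_t'(x)\,\ph(x)\,dx,\qquad\beta_t^2=b(\operatorname{Re}z_t)\frac{\operatorname{Re}z_t'}{|z_t'|^2},
$$
and $z_t(\xi)=\zeta_t^{-1}(\xi-i)$.

The kernel of $B_t$ is continuous in $(t,\xi,x)$. Uniformly in $t$, it has compact support in $\xi$ and decays exponentially in $x$. Thus $B_t$ is continuous in the Hilbert--Schmidt norm, and $G_t'=B_t^*B_t$ is continuous in trace norm. Moreover, $B_t$ is injective. Indeed, if $B_t\ph=0$, then the real-analytic function $s'*(\ph\circ x_t)$ vanishes on an interval. So it vanishes everywhere, and $\ph=0$ by the Fourier transform.

By Proposition \ref{prop:operators}(2), $B_t\one_{\mathcal N}(G_t)=0$ for almost every $t$. The claim follows from the injectivity of $B_t$.
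\end{proof}

In Section \ref{sec:pos} we show that $\gamma>0$ outside a locally finite set, which gives Theorem \ref{thm:lyap}(2). Let $\mathcal N(\omega)$ be the set of $\nu\ge0$ for which either $\gamma(\nu)=0$ or \eqref{eq:FK} fails. The set $\{(\omega,\nu):\nu\in\mathcal N(\omega)\}$ is Borel. By Fubini's theorem, $\mathcal N(\omega)$ has Lebesgue measure zero almost surely.

Clearly $\mathcal N(\theta\omega)=\mathcal N(\omega)$. Moreover, $\mathcal N(\omega)$ does not depend on $\omega_0$. Indeed, if $\omega$ and $\omega'$ differ only at $j=0$, then \eqref{eq:hol} gives
$$
A^n_{\omega'}H^+_{\omega,\omega'}=H^+_{\theta^n\omega,\theta^n\omega'}A^n_\omega .
$$
For $n\ge1$, the maps $H^+$ in this formula and their inverses are uniformly bounded, by continuity and compactness. For $n\le-1$ we use $H^-$.

We claim that $G_\omega$ has pure point spectrum outside $\mathcal N(\omega)$. The operator $(1+|\xi|)^{-1}(L_\omega+1)^{-1}$ is Hilbert--Schmidt, since the resolvent maps $L^2$ into $H^1$. By Propositions \ref{prop:operators}(1) and \ref{prop:plane}(3), for spectrally almost every $\nu$ there is a nonzero solution $u\in E_\omega(\nu)$ of \eqref{eq:strip} with $u/(1+|\xi|)\in L^2$. For such a function,
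$$
\|A_\omega^nu\|_Y\le C(1+|n|).
$$
If $\nu\notin\mathcal N(\omega)$, Proposition \ref{prop:matrices}(2) forces $u$ to lie on the contracting line in both directions, so that
$$
\|A^n_\omega u\|_Y\le C_\eps e^{-(\gamma(\nu)-\eps)|n|}.
$$
Since $K$ maps $Y$ into $L^\infty_{loc}$, the elements of the planes $E_\omega$ are bounded on $[0,1/h_-]$ by a uniform multiple of their norm. Hence $\ph=u\circ\xi_\omega$ is $O(e^{-(\gamma(\nu)-\eps)|x|})$, and $\nu$ is an eigenvalue. There are only countably many eigenvalues, so the claim follows. The same argument shows that every eigenvalue outside $\mathcal N(\omega)$ is simple and has an exponentially decaying eigenfunction. As $\mathcal N(\omega)$ is almost surely a null set, Theorem \ref{thm:lyap}(3) is proved.

Finally, assume that $\mu$ has a nonzero absolutely continuous part. The spectral measures of $G_\omega$ depend measurably on $\omega$, so $\{\one_{\mathcal N(\omega)}(G_\omega)=0\}$ is an event. By Lemma \ref{lem:avg} and Fubini's theorem, it has positive probability. It is invariant under $\theta$, so it has probability one. This gives the spectral statements of Theorem \ref{thm:loc}. Expanding $\eta_0$ in eigenfunctions, we see that $\{\eta(t):t\in\R\}$ is relatively compact in $L^2(\R)$, and \eqref{eq:tight} follows. \qed

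\section{On the positivity of the Lyapunov exponent}\label{sec:pos}
It remains to prove that the zeros of $\gamma$ form a locally finite set. Fix $a<a'$ in $I$. Let $\mathbf a$ be the constant sequence equal to $a$, and let $\mathbf a'$ be obtained from it by putting $a'$ at $j=0$. We consider two automorphisms of the plane $E_{\mathbf a}(\nu)$:
$$
M=A_{\mathbf a},\qquad N=H^+_{\mathbf a',\mathbf a}H^-_{\mathbf a,\mathbf a'} .
$$
The first is the monodromy of a periodic bottom, and the second describes the scattering by one defect. Set
$$
d(\nu)=\det\,[M^2,NM^2N^{-1}],\qquad[P,Q]=PQ-QP .
$$
This function does not depend on the choice of a basis, so it is real-analytic on $[0,\infty)$. We show that it vanishes wherever $\gamma$ does, and that it is not identically zero.

\subsection{A consequence of a vanishing exponent}

\begin{proposition}
If $\gamma(\nu)=0$, then $d(\nu)=0$.
\end{proposition}
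\begin{proof}
For $\omega\in I^\Z$, let $\omega^+$ be obtained by replacing $\omega_j$ with $a$ for all $j<0$. Let $\omega^-$ be obtained by replacing $\omega_j$ with $a$ for all $j\ge0$. Linear maps act on measures on projective lines by push-forward.

The projective bundle of $E$ over $I^\Z$ is compact, so it carries an $A$-invariant probability which projects to $\mu^\Z$. Its conditional measures satisfy $A_\omega m_\omega=m_{\theta\omega}$ almost surely.

\medskip
\noindent{\bf Step 1.} We show that $\hat m_\omega=H^+_{\omega,\omega^+}m_\omega$ depends only on $\omega^+$, almost surely. By \eqref{eq:hol}, the bounded maps $H^+_{\omega,\omega^+}$ conjugate $A$ to
$$
\hat A_{\omega^+}=H^+_{\theta(\omega^+),(\theta\omega)^+}A_{\omega^+}:E_{\omega^+}\to E_{(\theta\omega)^+}.
$$
This is a cocycle over the one-sided shift, and both its exponents vanish. The measures
$$
m^+_{\omega^+}=\mathbb E[\hat m_\omega\mid\omega_j,\ j\ge0]
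$$
are the conditional measures of an $\hat A$-invariant probability. By Proposition \ref{prop:matrices}(1), $\hat A_{\omega^+}m^+_{\omega^+}=m^+_{(\theta\omega)^+}$ almost surely. Consequently,
$$
\mathbb E[\hat m_\omega\mid\omega_j,\ j\ge-n]=\hat A^n_{(\theta^{-n}\omega)^+}m^+_{(\theta^{-n}\omega)^+}=m^+_{\omega^+}.
$$
Letting $n\to\infty$, the martingale convergence theorem gives $\hat m_\omega=m^+_{\omega^+}$. The same argument applies to $A^{-1}$ and $H^-$. Therefore, for suitable measures $m^-_{\omega^-}$,
\begin{equation}\label{eq:su}
H^+_{\omega^+,\omega}m^+_{\omega^+}=m_\omega=H^-_{\omega^-,\omega}m^-_{\omega^-}\qquad\text{almost surely}.
\end{equation}

\medskip
\noindent{\bf Step 2.} We construct a continuous version of $m_\omega$. By Fubini's theorem, there is a value $\alpha$ of $\omega^-$ for which \eqref{eq:su} holds for almost every $\omega^+$. Let $\alpha\vee\omega$ be the sequence equal to $\alpha$ for $j<0$ and to $\omega$ for $j\ge0$. The family
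$$
\bar m_\omega=H^+_{\alpha\vee\omega,\,\omega}\,H^-_{\alpha,\,\alpha\vee\omega}\,m^-_\alpha
$$
is continuous on $I^\Z$. By \eqref{eq:su}, it equals $m_\omega$ almost surely. The measure $\mu^\Z$ has full support in $I^\Z$. So, by continuity, $A_\omega\bar m_\omega=\bar m_{\theta\omega}$ for every $\omega$, and $H^\pm_{\omega,\omega^\pm}\bar m_\omega$ depends only on $\omega^\pm$, that is, it equals $\bar m_{\omega^\pm}$.

Now $\theta\mathbf a=\mathbf a$, $(\mathbf a')^-=\mathbf a$ and $(\theta\mathbf a')^+=\mathbf a$. Using \eqref{eq:hol}, we conclude that both $M$ and $N$ preserve $\bar m_{\mathbf a}$.

\medskip
\noindent{\bf Step 3.} The maps $M$ and $NMN^{-1}$ have determinant one and preserve $\bar m_{\mathbf a}$. We apply Proposition \ref{prop:matrices}(3). If $\bar m_{\mathbf a}$ is supported on at most two points, then the squares of these maps have a common eigenvector. Otherwise both maps are rotations for one scalar product, and they commute. In either case $d(\nu)=0$.
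\end{proof}

\subsection{The long wave limit}
Let $\tau=\tau(\mathbf a)>0$ and $c=c^+(\mathbf a,\mathbf a')-c^-(\mathbf a,\mathbf a')$.

\begin{proposition}
We have $c<0$, and $d(\nu)=-64\tau c^2\nu^3+o(\nu^3)$ as $\nu\to0$.
\end{proposition}
\begin{proof}
The domain $\Omega_{\mathbf a}$ is strictly contained in $\Omega_{\mathbf a'}$. Thus $\psi_{\mathbf a'}-\psi_{\mathbf a}$ is positive in $\Omega_{\mathbf a}$ and vanishes on the surface. By Hopf's lemma and the Cauchy--Riemann equations, $\xi_{\mathbf a'}-\xi_{\mathbf a}$ is strictly decreasing along the surface. Hence $c<0$.

For $u\in E(\rho)$, write
$$
u-\nu K(\rho u)=p(u)+q(u)\,\xi .
$$
For small $\nu$, a Neumann series in $Y$ shows that $(p,q)$ are coordinates on $E(\rho)$, analytic in $\nu$. At $\nu=0$ we have $E=\mathcal P$, and $M$, $N$ are the translations by $\tau$ and $c$. Their matrices are
$$
\begin{pmatrix}1&\tau\\0&1\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}1&c\\0&1\end{pmatrix}.
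$$
We also need the lower left entries to first order in $\nu$.

By the first formula in \eqref{eq:K}, the translate $u(\cdot+s)\in E(\rho(\cdot+s))$ satisfies
\begin{equation}\label{eq:q1}
q(u(\cdot+s))=q(u)-\nu\int_0^s\rho u .
\end{equation}
Next, let $\tilde u$ be given by \eqref{eq:holformula}, and put $\sigma=\tilde\rho\tilde u-\rho u\in X_+$. Then $\tilde u-u=\nu K_+\sigma$, and \eqref{eq:K} gives
\begin{equation}\label{eq:q2}
q(\tilde u)=q(u)+\nu\int_0^\infty\sigma .
\end{equation}

Suppose now that $u\in E_\omega$ and $u=1+O(\nu)$ in $Y$. Since $x_\omega(\tau(\omega))=1$, formula \eqref{eq:q1} gives
$$
q(A_\omega u)=q(u)-\nu+O(\nu^2).
$$
Moreover, $\tilde u-u=O(\nu)$ in $X_+$. So, by \eqref{eq:tail},
$$
\int_0^\infty\sigma=\int_0^\infty(\tilde\rho-\rho)+O(\nu)=-x_{\omega'}(c^+)+O(\nu).
$$
On the other hand, \eqref{eq:q1} gives $q(\tilde u)=q(H^+_{\omega,\omega'}u)-\nu x_{\omega'}(c^+)+O(\nu^2)$. Comparing with \eqref{eq:q2}, we obtain
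$$
q(H^+_{\omega,\omega'}u)=q(u)+O(\nu^2).
$$
By reflection, the same holds for $H^-$. Hence the lower left entries of $M$ and $N$ are $-\nu+O(\nu^2)$ and $O(\nu^2)$, respectively.

Put $\eps=\sqrt\nu$. In the coordinates $(p,q/\eps)$ we have $M=\mathrm{Id}+\eps M_1+O(\eps^2)$ and $N=\mathrm{Id}+\eps N_1+O(\eps^2)$, where
$$
M_1=\begin{pmatrix}0&\tau\\-1&0\end{pmatrix},\qquad N_1=\begin{pmatrix}0&c\\0&0\end{pmatrix}.
$$
Then $NM^2N^{-1}-M^2=2\eps^2[N_1,M_1]+O(\eps^3)$, and therefore
$$
[M^2,NM^2N^{-1}]=4\eps^3[M_1,[N_1,M_1]]+O(\eps^4)=8c\,\eps^3\begin{pmatrix}0&\tau\\1&0\end{pmatrix}+O(\eps^4).
$$
Taking the determinant gives the expansion.
\end{proof}

The analytic function $d$ is thus not identically zero, and its zeros form a locally finite subset of $[0,\infty)$. This set contains all the zeros of $\gamma$. The proofs of Theorems \ref{thm:loc} and \ref{thm:lyap} are complete.

\end{document}
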